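\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[round]{natbib}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\mG}{\mathbb G}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ri}{ri}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Nor}{Nor}
\DeclareMathOperator{\proj}{proj}

\begin{document}

\title[Hyperstability and Index Theory]{Hyperstability and Index/Degree Theories for Polytope- and Extensive-form Games}
\author{Claude}
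\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a component of equilibria of a finite game is robust to payoff perturbations of every equivalent game if and only if its index is nonzero, as conjectured by Hauk and Hurkens. There is no restriction on the payoffs or on the number of players. A single equivalent game decides the matter, and its size depends only on the strategy sets. The hyperstable sets of Kohlberg and Mertens are exactly the components of nonzero index. For extensive-form games, nonzero degree is equivalent to robustness to perturbations of the terminal payoffs of one enlarged tree.
\end{abstract}

\maketitle

\section{Introduction}

The index of a component of equilibria, or equivalently its degree, is used to certify that the component survives small changes in payoffs. \citet{P2022} developed both notions for \textit{polytope-form games}, in which strategy sets are polytopes and payoffs are multiaffine. His first main theorem shows that they coincide and are unaffected by the identification of equivalent strategies. His second shows that, in an extensive-form game, they can be computed from the terminal payoffs by restricting the strategy sets to their interiors and passing to a limit. A component of nonzero degree is therefore robust in every presentation of the game.

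These theorems give a sufficient condition for robustness and leave open what degree zero means. A component of index zero may be robust in a given normal form, as \citet{HH2002} showed in response to a conjecture of \citet{GW1997}. Hauk and Hurkens conjectured in turn that such a component always fails to be robust in some \textit{equivalent} game. Robustness in all equivalent games is the property behind the \textit{hyperstable} sets of \citet{KM1986}.

Several results come close to this conjecture. \citet{GW2005} proved that, for each $\delta>0$, a component of index zero is eliminated by a $\delta$-perturbation of some equivalent game. That game depends on $\delta$, so their theorem characterizes a property that is a priori stronger, \textit{uniform} hyperstability. The same dependence is present in the version for games of the theorem of \citet{ON1953} due to \citet{GLP2023}. The conjecture itself was proved by \citet{vS2004} for outside-option components of bimatrix games, and by \citet{PP2025} for generic two-player extensive-form games. \citet{P2026} proved that nonzero index is equivalent to robustness for isolated, completely mixed equilibria whose Jacobian has corank one. \citet[Section 2]{GW2025} report that Pahl and Pimienta have extended their theorem to generic extensive-form games with any number of players, and they conjecture that the equivalence does \textit{not} extend to all finite games.

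This paper shows that it does. Give each player $k$ additional binary choices, which we call \textit{switches}, that have no effect on payoffs. In normal form this replaces each pure strategy by $2^k$ copies. We prove that there is a $k$, depending only on the strategy sets, such that a closed set of equilibria is robust in this one game if and only if it contains a component of nonzero index. This proves the conjecture of Hauk and Hurkens and identifies all hyperstable sets. It follows from a more precise result: in one fixed equivalent game, arbitrarily small perturbations realize any prescribed finite list of equilibria with signs compatible with the indices of the components.

For extensive-form games we strengthen the second theorem of \citet{P2022} in two ways. Switches can be added to a game tree, and the enlarged tree has a structure theorem over its terminal payoffs with unrestricted strategy sets. The degree is thus obtained without a limit. Moreover, with enough switches, nonzero degree is necessary as well as sufficient for robustness to perturbations of these terminal payoffs.

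The proof shares two ideas with \citet{GW2005} and \citet{GLP2023}. Hopf's extension theorem removes equilibria of total index zero, and a player's choice among duplicates sets a small bonus for another player. We also use the familiar devices that make equilibria perform arithmetic and logical operations (cf.\ \citealp{B1979,D2003,DGP2009,L2016}). The new step is a bound on the amount of computation that is needed. We never approximate the map given by Hopf's theorem. We retain only a finite cover that records signs of its coordinates. Such a cover can be transported by homeomorphisms, and only finitely many topological situations occur as the payoffs and $\delta$ vary. Hence a bounded number of switches suffices.

Section \ref{prelim} reviews the index and degree. Section \ref{polytope} treats polytope- and normal-form games, and its main result is Theorem \ref{main}. Section \ref{extensive} treats game trees, and its main result is Theorem \ref{tree}. The longer proofs are in the Appendix.

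\section{Index and Degree in Polytope form: A Review}\label{prelim}

\subsection{Preliminary Definitions and Notation}
The set of players is $\N=\{1,\dots,N\}$, and $n+1$ is read modulo $N$. We assume throughout that $N\geq2$.\footnote{A one-player game has a single component, of index $+1$, so the conjecture is trivial in that case.} Let $I\equiv[-1,1]$, let $\Vert\cdot\Vert$ be the maximum norm, and let $\ri$ denote relative interior.

A \textit{polytope-form game} $V$ consists of polytopes $P_n\subset\R^{d_n}$, $d_n\geq1$, and payoff functions $V_n:P\to\R$ on $P\equiv\times_nP_n$ that are affine in each player's strategy. Put $d\equiv\sum_nd_n\geq2$. Normal-form games are the case of simplices. The set $E(V)$ of equilibria has finitely many connected components. For $g=(g_n)_n\in\R^d$, the game $V\oplus g$ has payoffs $V_n(p)+\langle g_n,p_n\rangle$.

A game $V'$ on $P'$ is a \textit{reduction} of $V$ if $V_n=V'_n\circ q$ for all $n$, where $q=\times_nq_n$ and each $q_n:P_n\to P'_n$ is affine and onto. Then $E(V)=q^{-1}(E(V'))$, and $q$ induces a bijection of components. Games $V$ and $\bar V$ are \textit{equivalent} if they have a common reduction, through maps $q$ and $\bar q$. The set \textit{corresponding} to $H\subset E(V)$ is then $\bar q^{-1}(q(H))$.

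A \textit{$\delta$-perturbation} of $V$ is a polytope-form game on $P$ whose payoffs are everywhere within $\delta$ of those of $V$. A closed set $H\subset E(V)$ is \textit{robust} in $V$ if, for every neighborhood $U$ of $H$, there is $\delta>0$ such that every $\delta$-perturbation has an equilibrium in $U$. Robustness to a restricted class of perturbations is defined in the same way.

\subsection{Index and Degree of Equilibria}\label{indexreview}
Extend each $V_n$ to a multiaffine function on $\times_n\R^{d_n}$. Let $v_n(p)$ be its gradient in $p_n$, which depends only on $p_{-n}$, and let $v\equiv(v_n)_n$. For a face $F$ of $P$, let $\Nor(F)$ be the cone of vectors $\nu\in\R^d$ such that $\langle\nu,\cdot\rangle$ is maximized over $P$ at every point of $F$. A profile $p\in\ri F$ is an equilibrium of $V\oplus g$ if and only if $v(p)+g\in\Nor(F)$.

Let $r:\R^d\to P$ be the Euclidean nearest-point retraction, and define
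\begin{equation}\label{hmap}
h_V(z)\equiv z-r(z)-v(r(z)).
\end{equation}
This map differs from the identity by a bounded map, so it is proper. We use the following facts from \citet[Sections 3.3--3.6, 5.2 and 5.3]{P2022}, which extend classical properties of normal-form games.
\begin{itemize}
\item[(I1)] The map $z\mapsto(r(z),h_V(z))$ is a homeomorphism from $\R^d$ onto $\{(p,g)\mid p\in E(V\oplus g)\}$, with inverse $(p,g)\mapsto p+v(p)+g$.
\item[(I2)] The index $\ind_V(Q)$ of a component $Q$ equals its degree, and both equal the local degree of $h_V$ over $0$ around $Z_Q\equiv\{p+v(p)\mid p\in Q\}$.\footnote{The formula is stated there for a standard embedding of the polytopes. It holds for any embedding, because $p\mapsto r(p+v(p))$ is a Nash map, all Nash maps give the same index, and the fixed point index is commutative.}
\item[(I3)] Corresponding components of equivalent games have the same index.
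\item[(I4)] The indices of the components sum to $+1$. The total index in an open set with no equilibria on its boundary is unchanged by sufficiently small perturbations. In particular, a component of nonzero index is robust.
\end{itemize}

Let $\Omega$ be the union, over the faces $F$ of $P$, of the open sets $\ri F+\ri\Nor(F)$. Its complement has dimension less than $d$. On each of these sets $r$ is the orthogonal projection to the affine hull of $F$, so $h_V$ is polynomial there. An equilibrium $p$ is \textit{regular} if $p+v(p)\in\Omega$ and the Jacobian of $h_V$ at this point is nonsingular.

\section{Polytope-form Games}\label{polytope}

In this section we define the equivalent game used throughout the paper, describe the equilibria that its perturbations can have, and deduce the characterization of nonzero index.

\subsection{Games with switches}
\begin{definition}
For $k\geq1$, the game $V^{[k]}$ has strategy sets $P_n\times I^k$ and payoffs $V_n\circ\pi$, where $\pi$ is the projection to $P$. The new coordinates are called \textit{switches}. A function of the strategy profile is \textit{simple} if it is a linear combination of monomials, each containing at most one coordinate of each player and at most one coordinate of $p$ altogether. A perturbation of $V^{[k]}$ is \textit{simple} if it adds a simple function to each player's payoff.
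\end{definition}

The game $V$ is a reduction of $V^{[k]}$. Simple perturbations are singled out because they will be induced by terminal payoffs in Section \ref{extensive}.

\begin{theorem}\label{realization}
For every $P$ and every integer $\bar m\geq1$ there is $k_0$ such that the following holds for all $k\geq k_0$. Let $V$ be any game on $P$. Let $p^1,\dots,p^m$ be equilibria of $V$, not necessarily distinct, with $m\leq\bar m$. Let $\kappa_1,\dots,\kappa_m$ be integers with $|\kappa_i|\leq\bar m$, equal to $\pm1$ if $N=2$, such that
\begin{equation}\label{compatible}
\sum_{i:\,p^i\in Q}\kappa_i=\ind_V(Q)\quad\text{for every component $Q$ of $E(V)$.}
\end{equation}
Then, for every $\delta>0$, some simple $\delta$-perturbation of $V^{[k]}$ has exactly $m$ equilibria $\hat p^1,\dots,\hat p^m$, and:
\begin{enumerate}
\item $\Vert\pi(\hat p^i)-p^i\Vert<\delta$, and $\pi(\hat p^i)=p^i$ if $p^1,\dots,p^m$ are distinct;
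\item $\hat p^i$ has index $\kappa_i$, and it is regular if $\kappa_i=\pm1$.
\end{enumerate}
\end{theorem}

The point of the theorem is that $k_0$ depends on neither $\delta$ nor $V$. An empty sum in \eqref{compatible} is zero, so all components of index zero can be eliminated at once.

The proof, in subsection \ref{proofrealization}, runs as follows. Some switches form a vector $b\in I^d$ and give the players the bonus $\e b$. Every equilibrium then yields a point of $M=\{(p,b)\mid p\in E(V\oplus\e b)\}$. By \eqref{compatible} and Hopf's theorem, there is a continuous $u:M\to\R^d$ that equals $\e b$ when $b$ is on the boundary of the cube and vanishes only at $m$ chosen points. The remaining switches find a nonzero coordinate $u_j$ and push $b_j$ to the endpoint of $I$ of the opposite sign. At that endpoint $u_j$ and $b_j$ must have the same sign, so no equilibrium lies away from the chosen points. Lemma \ref{bounded} shows that a procedure with this effect can be carried out with a bounded number of switches.

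\subsection{Equivalence of Robustness and Nonzero Index}

\begin{theorem}\label{main}
For every $P$ there is $k$ such that, for every game $V$ on $P$ and every closed set $H\subset E(V)$, the following are equivalent:
\begin{enumerate}
\item $H$ contains a component of $E(V)$ of nonzero index;
\item in every game equivalent to $V$, the set corresponding to $H$ is robust;
\item $\pi^{-1}(H)$ is robust to simple perturbations of $V^{[k]}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Statement (1) implies (2) by (I3) and (I4), and (2) implies (3) for any $k$.

To choose $k$, we bound $\sum_Q|\ind_V(Q)|$ independently of $V$. The sets $h_V^{-1}(g)$ form a semi-algebraic family, parametrized by $g$ and the coefficients of $V$. By Hardt's theorem (subsection \ref{tools}), those that are finite have at most $\bar m$ points, where $\bar m$ depends only on $P$. Fix $V$. By Sard's theorem, for almost every $g$ the compact set $h_V^{-1}(g)$ lies in $\Omega$ and consists of points with nonsingular Jacobian. It is then finite. For small such $g$, (I2) gives at least $|\ind_V(Q)|$ of these points near each $Z_Q$. Hence $\sum_Q|\ind_V(Q)|\leq\bar m$. Let $k$ be given by Theorem \ref{realization} for $P$ and $\bar m$.

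Suppose (1) fails. In each component $Q$ of nonzero index choose a point outside $H$. List it $|\ind_V(Q)|$ times, each time with $\kappa_i$ equal to the sign of $\ind_V(Q)$. Since $H$ is closed, it has a neighborhood $U$ whose closure contains none of these points. For every sufficiently small $\delta$, Theorem \ref{realization} gives a simple $\delta$-perturbation of $V^{[k]}$ with no equilibrium in $\pi^{-1}(U)$. Thus (3) fails.
\end{proof}

\subsection{Normal-form Games and Hyperstability}
Let $\mG$ be a normal-form game with pure strategy sets $S_n$ and mixed strategy sets $\Sigma_n$. Following \citet{KM1986}, a set of equilibria is \textit{hyperstable} if it is minimal among the closed sets of equilibria that are robust in every equivalent normal-form game.\footnote{Payoff-equivalent mixed strategies are identified in this definition, so the sets considered are unions of equivalence classes. Components are such sets.} Let $\mG^{[k]}$ be the normal-form game with pure strategy sets $S_n\times\{-1,1\}^k$ in which the second factor does not affect payoffs.

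\begin{corollary}\label{hyper}
There is $k$, depending only on $|S_1|,\dots,|S_N|$, such that the following are equivalent for a component $Q$ of $\mG$: its index is nonzero; it is robust in every equivalent normal-form game; it is robust in $\mG^{[k]}$. The hyperstable sets of $\mG$ are exactly its components of nonzero index.
\end{corollary}

\begin{proof}
Let $V$ be the mixed extension of $\mG$, and take $k$ from Theorem \ref{main}. The pure strategies of $\mG^{[k]}$ are the vertices of $\Sigma_n\times I^k$, so taking barycenters is a reduction map $q$ from $\mG^{[k]}$ to $V^{[k]}$. If $\hat V$ is a $\delta$-perturbation of $V^{[k]}$, then $\hat V\circ q$ is a $\delta$-perturbation of $\mG^{[k]}$ with equilibrium set $q^{-1}(E(\hat V))$. Robustness of a closed set in $\mG^{[k]}$ therefore implies (3) of Theorem \ref{main}. So a closed set of equilibria is robust in $\mG^{[k]}$, or in all equivalent normal-form games, exactly when it contains a component of nonzero index. The minimal such sets are these components.
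\end{proof}

In particular, hyperstable sets are connected. By the theorem of \citet{GW2005}, hyperstability and uniform hyperstability of components coincide in every finite game. The exact count in Theorem \ref{realization} also passes to the normal form, as we show in subsection \ref{proofnormal}.

\begin{corollary}\label{normaloneill}
In Theorem \ref{realization}, let $V$ be the mixed extension of $\mG$ and let each $\kappa_i$ be $\pm1$. For every $\delta>0$, some $\delta$-perturbation of $\mG^{[k]}$ has exactly $m$ equilibria. The $i$-th has index $\kappa_i$ and projects to a profile within $\delta$ of $p^i$.
\end{corollary}

\begin{remark}
\citet{GLP2023} prescribe completely mixed profiles near the components, and their equivalent game varies with $\delta$. Here the prescribed points lie in the components and the game is fixed. \citet{P2026} asks whether indices other than $\pm1$ can be prescribed. Theorem \ref{realization} shows that they can in polytope form when $N\geq3$. We do not estimate the least possible $k$.
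\end{remark}

\section{Extensive-form Games}\label{extensive}

Fix a game tree $\Gamma$ with perfect recall and terminal nodes $Z$, in which Nature's moves have positive probability. For $\omega\in Z$, let $p_n(\omega)$ be the probability that a given mixed strategy of player $n$ chooses all of his actions on the path to $\omega$. The vectors $(p_n(\omega))_\omega$ form a polytope $C_n$, which is the \textit{enabling strategy set} of \citet{GW2002} up to repeated and constant coordinates. Terminal payoffs $G\in\R^{N|Z|}$ define a polytope-form game $V^e$ on $C\equiv\times_nC_n$, the \textit{enabling form}, which is a reduction of the normal form.

For a component $Q\subset C$, \citet[Section 4.2]{P2022} defines $\deg_G(Q)$ as the limit of the total degree near $Q$ when $C$ is replaced by polytopes in its relative interior that converge to it. He proves that
\begin{equation}\label{pahl}
\deg_G(Q)=\ind_{V^e}(Q).
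\end{equation}

\begin{example}
The following game, from \citet{GW2002} and \citet{P2022}, shows why the tree has to be enlarged. Player 1 chooses $T$, with payoffs $(2,2)$, or $B$. After $B$, player 2 chooses $L$, with payoffs $(3,3)$, or $R$, with payoffs $(1,1)$. The equilibrium $(B,L)$ is strict, so the other component, in which $T$ is played, has degree zero. Yet $(T,R)$ is an equilibrium for all nearby terminal payoffs. Those papers also show that the equilibrium graph over the terminal payoffs of this tree has no structure theorem.
\end{example}

\subsection{Game trees with switches}
For $k\geq1$, define the tree $\Gamma^{[k]}$ as follows.\footnote{A move of Nature that reaches otherwise excluded information sets is also used by \citet{PP2025}.}
\begin{enumerate}
\item Nature draws $\theta$ uniformly from $\{0,\dots,k\}^N$ and tells each player $n$ only $\theta_n$.
\item Each player with $\theta_n\geq1$ chooses a sign, which no other player observes.
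\item The tree $\Gamma$ is played, with Nature choosing uniformly at the nodes of each player with $\theta_n\geq1$. A player with $\theta_n=0$ has the information he has in $\Gamma$: the copies of each of his information sets form a single information set.
\end{enumerate}

Each player keeps his information sets and gains $k$ binary ones, none of which precedes or follows another of his own. So $\Gamma^{[k]}$ has perfect recall. Its enabling strategy sets are identified with $C_n\times I^k$, where the switch $w_{n,l}$ is the expected sign chosen by $n$ when $\theta_n=l$.

Let $\mathcal G^{[k]}$ be the space of terminal payoffs of $\Gamma^{[k]}$. Define $G^{[k]}\in\mathcal G^{[k]}$ to pay $(k+1)^NG(\omega)$ when $\theta=0$ and play ends at $\omega$, and to pay zero when $\theta\neq0$. The enabling form of $G^{[k]}$ is $(V^e)^{[k]}$, so $G^{[k]}$ is equivalent to $G$.

\begin{lemma}\label{terminal}
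There is a linear map assigning to each simple function on $\times_n(C_n\times I^k)$ a function on the terminal nodes of $\Gamma^{[k]}$ that has it as its expectation.
\end{lemma}

\begin{proof}
It suffices to realize each monomial, since we can then choose a basis of monomials. Consider $p_n(\omega)\prod_{n'\in J}w_{n',l(n')}$, where $n\notin J$. Fix $\theta$ with $\theta_n=0$, with $\theta_{n'}=l(n')$ for $n'\in J$, and with all other entries equal to $1$. When Nature draws $\theta$ and play ends at $\omega$, pay the product of the signs chosen by the players in $J$. Otherwise pay zero. The expectation is a positive multiple of the monomial. For a monomial in switches only, do the same with a $\theta$ that has no zero entry.
\end{proof}

\subsection{Structure Theorem and Robustness}
Let $\mathcal E^{[k]}$ be the graph of the Nash equilibria of $\Gamma^{[k]}$, in unrestricted enabling strategies, over $\mathcal G^{[k]}$. Let $\proj:\mathcal E^{[k]}\to\mathcal G^{[k]}$ be the projection.

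\begin{theorem}\label{tree}
The following statements hold.
\begin{enumerate}
\item For every $k\geq1$ there is a homeomorphism $\Theta:\mathcal E^{[k]}\to\mathcal G^{[k]}$ such that $\proj\circ\Theta^{-1}$ is properly homotopic to the identity. With the orientation given by $\Theta$, the local degree of $\proj$ around $\{G^{[k]}\}\times\pi^{-1}(Q)$ is $\deg_G(Q)$, for every $G$ and every component $Q$ of its equilibria.
\item There is $k$, depending only on $\Gamma$, such that for every $G$ and every component $Q$ of its equilibria, $\deg_G(Q)\neq0$ if and only if $\pi^{-1}(Q)$ is robust to perturbations of the terminal payoffs $G^{[k]}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1), Lemma \ref{terminal} allows us to use the construction of \citet{KM1986}. Embed each $C_n\times I^k$ as a full-dimensional polytope, so that their product lies in some $\R^D$. By the lemma, $\mathcal G^{[k]}$ contains a subspace, identified with $\R^D$, whose element $g$ induces the payoffs $\langle g_n,\hat p_n\rangle$. Choose a complement $\mathcal L$. For $Y\in\mathcal L$, let $v_Y$ and $h_Y$ be the maps of subsection \ref{indexreview} for its enabling form. By (I1),
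\[
\Theta(Y,g,\hat p)\equiv(Y,\hat p+v_Y(\hat p)+g)
\]
is a homeomorphism, and $\proj\circ\Theta^{-1}(Y,z)=(Y,h_Y(z))$. Since $\Vert h_Y(z)-z\Vert$ is at most a constant times $1+\Vert Y\Vert$, the linear homotopy to the identity is proper.

Write $G^{[k]}=(Y_0,g_0)$. The homotopy $(Y,z)\mapsto(Y,h_{Y_0+t(Y-Y_0)}(z))$ leaves the preimage of this point unchanged. The local degree in question is therefore that of $h_{Y_0}-g_0$ over $0$. This is the map \eqref{hmap} for $(V^e)^{[k]}$, so (I2), (I3) and \eqref{pahl} give the value $\deg_G(Q)$.

For (2), take $k$ from Theorem \ref{main} with $P=C$. If $\deg_G(Q)\neq0$, robustness follows from \eqref{pahl}, (I3) and (I4). Conversely, by Lemma \ref{terminal}, small simple perturbations are induced by small perturbations of terminal payoffs. Robustness to the latter thus implies (3) of Theorem \ref{main} for $H=Q$, and hence $\deg_G(Q)\neq0$.
\end{proof}

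\section{Appendix}

\subsection{Auxiliary Results from Topology and Semi-algebraic Geometry}\label{tools}
We use three classical theorems.

\smallskip\noindent
\textit{Hopf's extension theorem} \citep[Chapter 5, Theorem 1.8]{H1976}. Let $W$ be a compact, connected, oriented smooth $d$-manifold with boundary, $d\geq2$. A continuous map $\partial W\to\mathbb S^{d-1}$ of total degree zero extends continuously to $W$. The same then holds for maps to $\R^d\setminus\{0\}$, by extending the norm to a positive function.

\smallskip\noindent
\textit{Hardt's theorem} \citep[Theorem 9.3.2]{BCR1998}. Let $T$ and $X$ be semi-algebraic sets, and let finitely many semi-algebraic subsets of $T\times X$ be given. Then $T$ has a finite partition into semi-algebraic sets $T'$ with the following property. For each $t_0\in T'$ there is a semi-algebraic homeomorphism $(t,\xi)\mapsto(t,\phi_t(\xi))$ of $T'\times X$ such that $\phi_t$ carries the fiber over $t_0$ of each given subset onto its fiber over $t$.

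\smallskip\noindent
\textit{The finiteness theorem} \citep[Theorem 2.7.2]{BCR1998}. A closed semi-algebraic subset of a Euclidean space is a finite union of sets defined by finitely many weak polynomial inequalities.

\smallskip
We also use an elementary rule for computing local degrees, which we call \textit{elimination}. Suppose a smooth map with an isolated zero has the form
\[
(\zeta,\zeta')\mapsto\big(\zeta-\varphi(\zeta'),\,\Upsilon(\zeta,\zeta')\big).
\]
Then its local degree equals that of $\zeta'\mapsto\Upsilon(\varphi(\zeta'),\zeta')$. Indeed, moving the first argument of $\Upsilon$ linearly from $\zeta$ to $\varphi(\zeta')$ does not change the zero set, and the resulting map is a product in the coordinates $(\zeta-\varphi(\zeta'),\zeta')$. The two Jacobian determinants at the zero also agree, by the Schur complement formula.

\subsection{Labellings of Bounded Size}\label{labellings}
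After rescaling, assume $P\subset(-1,1)^d$. Let $X\equiv I^d\times I^d$, with points $\xi=(p,b)$. We write $b_1,\dots,b_d$ for the coordinates of $b$, and $b_{[n]}\in I^{d_n}$ for the block matching $p_n$. Player $n$ \textit{owns} $p_n$, and player $n+1$ owns $b_{[n]}$.

If $N\geq3$, a \textit{test} is any polynomial in $\xi$. If $N=2$, a \textit{test} is an affine function of the coordinates owned by one player. A subset of $X$ has \textit{size at most $L$} if it is a union of at most $L$ \textit{pieces} of the form
\[
\{\xi\in X\mid f_1(\xi)\geq0,\dots,f_L(\xi)\geq0\},
\]
where the $f_l$ are tests of degree at most $L$. Their coefficients are unrestricted.

In what follows $j$ ranges over $\{1,\dots,d\}$ and $s$ over $\{-1,1\}$. A \textit{configuration} is a family $(K,(A_j^s)_{j,s})$ of compact subsets of $X$. It is \textit{admissible} if there is a continuous $u:X\to\R^d$ with $u\neq0$ on $K$ and $su_j\geq0$ on each $A_j^s$. A \textit{labelling} of the configuration is a family of compact sets $C_j^s\subset X$ such that
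\begin{equation}\label{labelling}
K\subset\bigcup_{j,s}C_j^s,\qquad C_j^s\cap A_j^s=\emptyset,\qquad C_j^s\cap C_j^{-s}=\emptyset.
\end{equation}

\begin{lemma}\label{bounded}
For every $L$ there is $L'$, depending only on $L$ and $d_1,\dots,d_N$, such that every admissible configuration of sets of size at most $L$ has a labelling by sets of size at most $L'$.
\end{lemma}

\begin{proof}
We begin with two observations. First, an admissible configuration has a labelling by finite unions of boxes, that is, products of closed intervals. Each point of $K$ has a box neighborhood in $X$ on which $su_j<0$ for some $(j,s)$. Take a finite subcover, and let $C_j^s$ be the union of the boxes assigned to $(j,s)$. Second, a homeomorphism of $X$ that carries one configuration onto another carries labellings to labellings.

\smallskip
\textit{Case $N\geq3$.} Padding with constant tests, we parametrize the configurations of sets of size at most $L$ by the Euclidean space $T$ of the coefficients of their tests. The sets $K$ and $A_j^s$ are then the fibers of $2d+1$ semi-algebraic subsets of $T\times X$. Apply Hardt's theorem to these subsets.

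Let $T'$ be a member of the partition that contains a parameter $t_0$ whose configuration is admissible. Fix a labelling $(C_j^s)$ of that configuration by finite unions of boxes. For each $t\in T'$, the sets $\phi_t(C_j^s)$ label the configuration at $t$. The set
\[
\{(t,\phi_t(\xi))\mid t\in T',\ \xi\in C_j^s\}
\]
is semi-algebraic and closed in $T'\times X$. Its closure in $T\times\R^{2d}$ therefore has the same fibers over $T'$. Describe this closure by the finiteness theorem and substitute $t$. This bounds the size of $\phi_t(C_j^s)$ independently of $t\in T'$. Let $L'$ be the largest of the finitely many bounds obtained.

\smallskip
\textit{Case $N=2$.} Write $X=X_1\times X_2$, where $X_n$ is the $d$-dimensional cube of coordinates owned by $n$. A configuration involves at most $(2d+1)L^2$ tests. The hyperplanes defined by the nonconstant ones cut each $X_n$ into a polytopal complex. Let $\mathcal T_n$ be its barycentric subdivision. The number of vertices of $\mathcal T_n$ is bounded in terms of $d$ and $L$. Each set of the configuration is a union of products $\sigma_1\times\sigma_2$ with $\sigma_n\in\mathcal T_n$.

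The \textit{type} of the configuration consists of the two abstract simplicial complexes and, for each of its sets, the list of the products contained in that set. There are finitely many types up to isomorphism. For each type that occurs for an admissible configuration, fix one such configuration as a model, and fix a labelling of it by finite unions of boxes.

Any other configuration of that type is the image of the model under $\phi_1\times\phi_2$, where each $\phi_n:X_n\to X_n$ is a simplicial homeomorphism. The image of a box $B_1\times B_2$ is the union of the sets
\[
\phi_1(B_1\cap\sigma_1)\times\phi_2(B_2\cap\sigma_2)
\]
over the pairs of $d$-simplices of the model. Since $\phi_n$ is an affine isomorphism on $\sigma_n$, each factor is defined by $3d+1$ affine inequalities in the coordinates of one player. The size of the transported labelling is thus bounded in terms of the model alone. Let $L'$ be the maximum over the models.
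\end{proof}

\subsection{Computing with Switches}\label{switches}
The coordinates of $b$ will be switches, owned as in subsection \ref{labellings}. To each switch $w$ we will assign an \textit{incentive} $c_w$, a simple function that involves no coordinate of the owner of $w$. For $\e,\lambda>0$, consider the simple perturbation
\begin{equation}\label{perturbation}
\hat V_n\equiv V_n(p)+\e\langle b_{[n]},p_n\rangle+\lambda\sum_{w\text{ owned by }n}w\,c_w.
\end{equation}
Each player's problem separates into the choice of $p_n$ and the choice of each of his switches. Hence a profile is an equilibrium of $\hat V$ if and only if $p\in E(V\oplus\e b)$ and every switch satisfies
\begin{equation}\label{rule}
c_w>0\implies w=1,\qquad c_w<0\implies w=-1.
\end{equation}
These conditions do not depend on $\lambda$. Large coefficients in the incentives can therefore be offset by taking $\lambda$ small.

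\subsubsection{Monomials}
Suppose $N\geq3$ and fix a bound on the degrees of the tests to be used. For each player $n$ and each nonconstant monomial $\xi^\alpha$ within this bound, introduce two switches $y=y_{n,\alpha}$ and $y'=y'_{n,\alpha}$, with $y$ owned by $n$. Write $\xi^\alpha=\xi_l\,\xi^\beta$, and let $n_0$ be the owner of $\xi_l$. Put $n_1\equiv n$ if $n\neq n_0$, and $n_1\equiv n+1$ otherwise. Then $n_1\neq n_0$, and $\{n,n_0,n_1\}$ has two elements. Give $y'$ to a player outside this set, and define
\[
\tau\equiv\xi_l\,y_{n_1,\beta},\qquad c_{y'}\equiv\tau-y,\qquad c_y\equiv y',
\]
where $y_{n_1,0}\equiv1$.

Under \eqref{rule}, $\tau>y$ would give $y'=1$ and then $y=1\geq\tau$, a contradiction. Likewise $\tau<y$ is impossible. By induction on the degree,
\begin{equation}\label{monomial}
y_{n,\alpha}=\xi^\alpha.
\end{equation}
If $\xi$ is interior to $X$, then $|y|<1$, which forces $y'=0$. In that case these values are the unique solution of \eqref{rule} for the monomial switches.

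For a test $f$, let $\tilde f$ be obtained by replacing each nonconstant monomial $\xi^\alpha$ by $y_{1,\alpha}$. If $N=2$, we introduce no monomial switches and put $\tilde f\equiv f$. In both cases $\tilde f$ is an affine function of the coordinates of one player, and it equals $f(\xi)$ in equilibrium.

\subsubsection{Detectors}
Let $n$ be a player, and let $\varphi_1,\dots,\varphi_\ell$ be \textit{inputs}, each an affine function of the coordinates of a single player. Their \textit{detector} consists of the following new switches. For each $l$, player $n+1$ owns a switch $t_l$. If $\varphi_l$ does not involve his coordinates, its incentive is $\varphi_l$. Otherwise player $n$ owns a switch $t'_l$ with incentive $\varphi_l$, and $t_l$ has incentive $t'_l$. Finally, player $n$ owns the \textit{output}, a switch with incentive $\sum_lt_l-\ell+1$. Condition \eqref{rule} gives:
\begin{itemize}
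\item[(D1)] The output is $1$ if all inputs are positive, and it is $-1$ if some input is negative.
\item[(D2)] If no input is zero, then \eqref{rule} has a unique solution for the switches of the detector, and all their incentives are nonzero.
\end{itemize}
A detector with a single input $\varphi$ is a \textit{chain} of switches $w_1,\dots,w_q$, $q\in\{2,3\}$, with incentives $\varphi,w_1,\dots,w_{q-1}$ and output $w_q$.

\subsection{Proof of Theorem \ref{realization}}\label{proofrealization}
Fix $V$, the $p^i$, the $\kappa_i$ and $\delta$. Put $\e\equiv\delta/(2d)$, $h\equiv h_V$, and
\[
M\equiv\{(p,b)\in P\times I^d\mid p\in E(V\oplus\e b)\},\qquad\chi(z)\equiv(r(z),h(z)/\e).
\]
By (I1), $\chi$ is a homeomorphism from $\{z\mid\Vert h(z)\Vert\leq\e\}$ onto $M$.

The set $M$ is the union, over the faces $F=\times_nF_n$ of $P$, of the subsets of $X$ defined by
\[
p_n\in F_n,\qquad v_n(p)+\e b_{[n]}\in\Nor(F_n)\qquad(n\in\N).
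\]
These conditions are weak inequalities in tests. When $N=2$ this holds because $v_n(p)+\e b_{[n]}$ is affine in the coordinates owned by $n+1$. Hence the size of $M$ is bounded in terms of $P$ alone.

\subsubsection{Choice of the equilibria}
The sets $Z_Q$ are compact, connected and disjoint, and their union is $h^{-1}(0)$. Choose disjoint, compact, connected smooth $d$-manifolds with boundary $W_Q\subset\R^d$ such that $Z_Q$ lies in the interior of $W_Q$ and $\Vert h\Vert<\e$ on $W_Q$. For instance, take the component containing $Z_Q$ of a small regular sublevel set of a smooth approximation to the distance from $Z_Q$.

If $p^i\in Q\cap\ri F$, choose $\nu\in\ri\Nor(F)$ so close to $v(p^i)$ that $z^i\equiv p^i+\nu$ is interior to $W_Q$. Then $z^i\in\Omega$ and $r(z^i)=p^i$. If the $p^i$ are not distinct, move the $z^i$ slightly within these open sets to make them distinct, keeping $\Vert r(z^i)-p^i\Vert<\delta$. The points $\xi^i\equiv\chi(z^i)$ of $M$ are distinct and interior to $X$.

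Near $z^i$ the map $\chi$ is smooth and has the smooth left inverse $(p,b)\mapsto p+v(p)+\e b$. Its derivative thus has rank $d$. So we can choose $d$ functions $x_1,\dots,x_d$, each of the form $\pm(\xi_l-\xi^i_l)$, whose composition with $\chi$ has positive Jacobian determinant at $z^i$. Identifying $\R^2$ with $\mathbb C$, define $f_i=(f_{i1},\dots,f_{id})$ by
\[
f_i\equiv\begin{cases}
\big((x_1+\sqrt{-1}\,x_2)^{\kappa_i},x_3,\dots,x_d\big)&\text{if }\kappa_i>0,\\
\big((x_1-\sqrt{-1}\,x_2)^{-\kappa_i},x_3,\dots,x_d\big)&\text{if }\kappa_i<0,\\
\big(x_1^2,x_2,\dots,x_d\big)&\text{if }\kappa_i=0.
\end{cases}
\]
Multiply $f_i$ by a positive constant so that $\Vert f_i\Vert\leq1$ on $X$. Each $f_{ij}$ is a test, since $\kappa_i=\pm1$ when $N=2$. The point $z^i$ is an isolated zero of $f_i\circ\chi$ of local degree $\kappa_i$, and the Jacobian there is nonsingular if $\kappa_i=\pm1$.

Choose disjoint closed Euclidean balls $D_i$ centered at the $z^i$, each interior to its $W_Q$, such that $z^i$ is the only zero of $f_i\circ\chi$ in $D_i$. Let $R_i\equiv\{\xi\mid\Vert\xi-\xi^i\Vert<\rho\}$. Take $\rho>0$ so small that the closed cubes $\cl(R_i)$ are disjoint and interior to $X$, and $M\cap\cl(R_i)\subset\chi(D_i)$. Require also that $\rho$ differ from all the numbers $|\xi^i_l-\xi^{i'}_l|$. Define
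\[
K\equiv M\setminus\bigcup_iR_i,\qquad
A_j^s\equiv\{\xi\in M\mid b_j=s\}\cup\bigcup_i\{\xi\in M\cap\cl(R_i)\mid sf_{ij}(\xi)\geq0\}.
\]

\begin{claim}\label{admissible}
The configuration $(K,(A_j^s))$ is admissible.
\end{claim}

\begin{proof}
Remove from $W_Q$ the interiors of the balls $D_i$ that it contains. The remaining manifold is connected because $d\geq2$. Map its boundary to $\R^d\setminus\{0\}$ by $h$ on $\partial W_Q$ and by $f_i\circ\chi$ on $\partial D_i$. By (I2) and \eqref{compatible}, the total degree is
\[
\ind_V(Q)-\sum_{i:\,p^i\in Q}\kappa_i=0.
\]
Applying Hopf's theorem for each $Q$, we obtain a continuous $h':\R^d\to\R^d$ that equals $h$ outside $\bigcup_QW_Q$, equals $f_i\circ\chi$ on $D_i$, and vanishes only at the $z^i$.

Let $u\equiv h'\circ\chi^{-1}$ on $M$, and extend it continuously to $X$. Then $u\neq0$ on $K$, and $u=f_i$ on $M\cap\cl(R_i)$. If $\xi=\chi(z)\in M$ has $b_j=s$, then $\Vert h(z)\Vert=\e$, so $z$ lies in no $W_Q$. Hence $u(\xi)=\e b$ and $su_j(\xi)=\e>0$. Thus $su_j\geq0$ on $A_j^s$.
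\end{proof}

\subsubsection{Construction of the perturbation}
The sizes of $K$ and of the $A_j^s$ are bounded in terms of $P$ and $\bar m$. By Lemma \ref{bounded}, the configuration has a labelling $(C_j^s)$ by sets of size at most $L'$, where $L'$ depends only on $P$ and $\bar m$.

For $\eta>0$, let $C_j^s(\eta)$ be obtained by replacing each inequality $f\geq0$ in the description of $C_j^s$ by $f+\eta\geq0$. These compact sets decrease to $C_j^s$ as $\eta\downarrow0$. Fix $\eta$ so small that they still satisfy \eqref{labelling}, and such that none of the functions $f+\eta$ vanishes at any $\xi^i$.

Let $n(j)$ be the player $n$ whose block $b_{[n]}$ contains $b_j$, so that $b_j$ is owned by $n(j)+1$. If $N\geq3$, introduce the monomial switches up to degree $\max\{L',\bar m,2\}$. Then introduce three families of detectors.
\begin{itemize}
\item[(a)] For each $j$, $s$ and each piece $\ell$ of $C_j^s$, a detector whose inputs are the functions $\tilde f+\eta$, where $f$ ranges over the tests defining that piece. Its output $a_{js\ell}$ is owned by $n(j)$.
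\item[(b)] For each $i$ and $j$, a detector whose inputs are the $4d$ functions $\rho\pm(\xi_l-\xi^i_l)$. Its output $e_{ij}$ is owned by the player whose coordinates appear in $\tilde f_{ij}$.
\item[(c)] For each $i$ and $j$, a chain with input $\tilde f_{ij}+e_{ij}-1$. Its output $o_{ij}$ is owned by $n(j)$.
\end{itemize}
The incentive of $b_j$ is
\begin{equation}\label{incentive}
c_{b_j}\equiv\Phi_j-\Psi_j,\qquad\Phi_j\equiv\sum_{s,\ell}s\,(1+a_{js\ell}),\qquad\Psi_j\equiv m-1+\sum_io_{ij}.
\end{equation}

The total number of switches introduced is at most a number $k_0$ that depends only on $P$ and $\bar m$. For $k\geq k_0$, give every unused switch of $V^{[k]}$ the incentive $1$. Choose $\lambda$ so small that the last term of \eqref{perturbation} is everywhere at most $\delta/2$ in absolute value. Then $\hat V$ is a simple $\delta$-perturbation of $V^{[k]}$. Three claims complete the proof.

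\begin{claim}\label{location}
In every equilibrium of $\hat V$, the point $\xi=(p,b)$ is one of $\xi^1,\dots,\xi^m$.
\end{claim}

\begin{proof}
In an equilibrium, $\xi\in M$ and $\tilde f=f(\xi)$ for every test in use. If $\xi\notin\cl(R_i)$, then $e_{ij}=-1$ by (D1). The input of the chain in (c) is then at most $-1$, so $o_{ij}=-1$. Since the closed cubes are disjoint, this happens for all $i$ but at most one, and hence $|\Psi_j|\leq1$. If $\xi\in R_i$, then $\Psi_j=o_{ij}$ and the input of the corresponding chain is $f_{ij}(\xi)$.

If $\xi\notin C_j^{-s}(\eta)$, then all the outputs $a_{j,-s,\ell}$ equal $-1$, so $s\Phi_j\geq0$. If in addition $\xi\in C_j^s$, then some $a_{js\ell}$ equals $1$, so $s\Phi_j\geq2$.

Suppose $\xi\in K$. Then $\xi\in C_j^s$ for some $(j,s)$, and hence $\xi\notin C_j^{-s}(\eta)$. Therefore $sc_{b_j}\geq2-1>0$, and \eqref{rule} gives $b_j=s$. But then $\xi\in A_j^s\cap C_j^s$, contrary to \eqref{labelling}.

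Suppose $\xi\in R_i\setminus\{\xi^i\}$. Then $f_i(\xi)\neq0$, so $sf_{ij}(\xi)<0$ for some $(j,s)$. Thus $\xi\in A_j^{-s}$, which gives $\xi\notin C_j^{-s}(\eta)$ and $s\Phi_j\geq0$. Also $\Psi_j=o_{ij}=-s$. Therefore $sc_{b_j}\geq1$ and $b_j=s$. This is impossible because $R_i$ is interior to $X$.
\end{proof}

\begin{claim}\label{unique}
For each $i$, the game $\hat V$ has exactly one equilibrium $\hat p^i$ with $\xi=\xi^i$.
\end{claim}

\begin{proof}
Since $\xi^i\in M$, we must show that \eqref{rule} has exactly one solution with $\xi=\xi^i$. As $\xi^i$ is interior to $X$, the monomial switches are uniquely determined. By the choices of $\eta$ and $\rho$, no input of a detector in (a) or (b) is zero. The chains in (c) with first index $i'\neq i$ have negative inputs. By (D2), the switches of all these detectors are uniquely determined and have nonzero incentives. The same is true of the unused switches.

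Since $f_i(\xi^i)=0$, the point $\xi^i$ belongs to every $A_j^s$, and hence to no $C_j^s(\eta)$. Thus $\Phi_j=0$ and $c_{b_j}=-o_{ij}$ for all $j$. It remains to consider the chain $w_1,\dots,w_q=o_{ij}$. Since $|b_j|<1$, condition \eqref{rule} forces $w_q=0$, and then successively $w_{q-1}=\dots=w_1=0$. These values do satisfy \eqref{rule}, both for $b_j$ and for the chain, because the input of the chain is $f_{ij}(\xi^i)=0$.
\end{proof}

Since $\pi(\hat p^i)=r(z^i)$, statement (1) of the theorem holds. The last claim is statement (2).

\begin{claim}\label{indexclaim}
The equilibrium $\hat p^i$ has index $\kappa_i$, and it is regular if $\kappa_i=\pm1$.
\end{claim}

\begin{proof}
We apply (I2) to $\hat V$. The variables of $h_{\hat V}$ are $z\in\R^d$ and one real variable $\zeta_w$ for each switch. They determine the profile in which $p=r(z)$ and $w$ is the point of $I$ nearest to $\zeta_w$. The components of $h_{\hat V}$ are
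\[
h(z)-\e b\qquad\text{and}\qquad\zeta_w-w-\lambda c_w.
\]
At the zero corresponding to $\hat p^i$ we have $z=z^i\in\Omega$ and $\zeta_w=w+\lambda c_w$. By the proof of Claim \ref{unique}, each switch has either $c_w\neq0$ or $|w|<1$. Hence $|\zeta_w|\neq1$, and the zero lies in the set $\Omega$ associated with $\times_n(P_n\times I^k)$.

We now simplify the map near this zero by eliminations and by linear changes of its components with positive determinant. These operations preserve the local degree and the nonsingularity of the Jacobian.

If $c_w\neq0$, then $|\zeta_w|>1$, so $w$ is locally constant and $\zeta_w$ appears only in its own component. Eliminate all these variables. For the other switches, $w=\zeta_w$ locally, and the component is $-c_w$ after division by $\lambda$.

For a pair $(y,y')$ of monomial switches, the components are $(-y',y-\tau)$. A rotation changes them to $(y-\tau,y')$. Eliminate these variables in order of increasing degree. This substitutes \eqref{monomial}, and so replaces $\tilde f_{ij}$ by $f_{ij}$.

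For the variables $(b_j,w_1,\dots,w_q)$, where the chain has output $o_{ij}$, the components are now
\[
(w_q,-f_{ij},-w_1,\dots,-w_{q-1}).
\]
A cyclic permutation, of sign $(-1)^q$, followed by $q$ changes of sign turns them into $(f_{ij},w_1,\dots,w_q)$. Eliminate the chains. What remains is the map
\[
(z,b)\mapsto\big(h(z)-\e b,\ f_i(r(z),b)\big).
\]
A linear change of components with determinant $\e^{-d}$ turns it into $(f_i(r(z),b),\,b-h(z)/\e)$. Eliminating $b$ leaves $f_i\circ\chi$. This map has local degree $\kappa_i$ at $z^i$, and its Jacobian there is nonsingular if $\kappa_i=\pm1$.
\end{proof}

\subsection{Proof of Corollary \ref{normaloneill}}\label{proofnormal}
Let $\hat P_n\equiv\Sigma_n\times I^k$, and let $q$ be the barycenter map from the proof of Corollary \ref{hyper}. Apply Theorem \ref{realization} with $\delta/2$ to obtain $\hat V$ and its regular equilibria $\hat p^i$. Let $F^i=\times_nF^i_n$ be the face with $\hat p^i\in\ri F^i$. The components of $\hat V\circ q$ are the fibers $q^{-1}(\hat p^i)$. We reduce each to a point by two further perturbations, both arbitrarily small.

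By regularity and the properness of $h_{\hat V}$, for small $g$ the game $\hat V\oplus g$ has exactly $m$ equilibria $\hat p^i(g)\in\ri F^i$, which are regular and have indices $\kappa_i$. The map $g\mapsto\hat p^i(g)$ is a local inverse of $h_{\hat V}$ followed by the orthogonal projection to the affine hull of $F^i$, so it is a submersion. It depends only on the part of $g$ parallel to $F^i$, because locally $h_{\hat V}(z+\nu)=h_{\hat V}(z)+\nu$ for $\nu$ orthogonal to $F^i$. Replacing $\hat V$ by $\hat V\oplus g$ for a small generic $g$, we may assume that no $\hat p^i_n$ lies in an affine subspace of dimension less than $\dim F^i_n$ spanned by vertices of $\hat P_n$.

Next choose a generic vector $\beta_n$, with one entry for each vertex of $\hat P_n$, and define
\[
\psi_n(\hat p_n)\equiv\max\{\langle\beta_n,\sigma_n\rangle\mid q_n(\sigma_n)=\hat p_n\},
\]
where $\sigma_n$ ranges over mixed strategies in $\mG^{[k]}$. This function is a minimum of finitely many affine functions. By genericity, its domains of linearity triangulate $\hat P_n$ without new vertices, and the maximizer $\sigma_n$ is always unique. By the previous paragraph, the restriction of $\psi_n$ to $F^i_n$ is affine near $\hat p^i_n$.

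Add $\mu\langle\beta_n,\sigma_n\rangle$ to the payoff of player $n$ in $\hat V\circ q$, where $\mu>0$. Under $q$, the equilibria of this game correspond bijectively to the profiles $\hat p$ in which each $\hat p_n$ maximizes $\hat V_n(\cdot,\hat p_{-n})+\mu\psi_n$. Such a profile is an equilibrium of $\hat V\oplus\mu\gamma$, where $\gamma_n$ is some convex combination of the gradients of the affine functions attaining $\psi_n$ at $\hat p_n$.

These vectors $\gamma$ lie in a bounded set. For small $\mu$, therefore, $\hat p=\hat p^i(\mu\gamma)$ for some $i$. Since $\psi_n$ is affine on $F^i_n$ near $\hat p^i_n$, the part of $\gamma$ parallel to $F^i$ is determined by $i$, and hence so is $\hat p$. The perturbed normal form thus has at most one equilibrium near each $q^{-1}(\hat p^i)$ and none elsewhere. By (I3) and (I4), that equilibrium exists and has index $\kappa_i$. \qed

\begin{thebibliography}{99}
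\small

\bibitem[Bochnak et al.(1998)]{BCR1998}
J.~Bochnak, M.~Coste, and M.-F.~Roy. \textit{Real Algebraic Geometry}. Springer, 1998.

\bibitem[Bubelis(1979)]{B1979}
V.~Bubelis. On equilibria in finite games. \textit{International Journal of Game Theory}, 8:65--79, 1979.

\bibitem[Daskalakis et al.(2009)]{DGP2009}
C.~Daskalakis, P.~W.~Goldberg, and C.~H.~Papadimitriou. The complexity of computing a Nash equilibrium. \textit{SIAM Journal on Computing}, 39:195--259, 2009.

\bibitem[Datta(2003)]{D2003}
R.~S.~Datta. Universality of Nash equilibria. \textit{Mathematics of Operations Research}, 28:424--432, 2003.

\bibitem[Govindan et al.(2023)]{GLP2023}
S.~Govindan, R.~Laraki, and L.~Pahl. O'Neill's theorem for games. arXiv:2312.03392, 2023.

\bibitem[Govindan and Wilson(1997)]{GW1997}
S.~Govindan and R.~Wilson. Equivalence and invariance of the index and degree of Nash equilibria. \textit{Games and Economic Behavior}, 21:56--61, 1997.

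\bibitem[Govindan and Wilson(2002)]{GW2002}
S.~Govindan and R.~Wilson. Structure theorems for game trees. \textit{Proceedings of the National Academy of Sciences}, 99:9077--9080, 2002.

\bibitem[Govindan and Wilson(2005)]{GW2005}
S.~Govindan and R.~Wilson. Essential equilibria. \textit{Proceedings of the National Academy of Sciences}, 102:15706--15711, 2005.

\bibitem[Govindan and Wilson(2025)]{GW2025}
S.~Govindan and R.~Wilson. Axiomatic equilibrium selection in generic extensive-form games. arXiv:2504.16908, 2025, revised version.

\bibitem[Hauk and Hurkens(2002)]{HH2002}
E.~Hauk and S.~Hurkens. On forward induction and evolutionary and strategic stability. \textit{Journal of Economic Theory}, 106:66--90, 2002.

\bibitem[Hirsch(1976)]{H1976}
M.~W.~Hirsch. \textit{Differential Topology}. Springer, 1976.

\bibitem[Kohlberg and Mertens(1986)]{KM1986}
E.~Kohlberg and J.-F.~Mertens. On the strategic stability of equilibria. \textit{Econometrica}, 54:1003--1037, 1986.

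\bibitem[Levy(2016)]{L2016}
Y.~J.~Levy. Projections and functions of Nash equilibria. \textit{International Journal of Game Theory}, 45:435--459, 2016.

\bibitem[O'Neill(1953)]{ON1953}
B.~O'Neill. Essential sets and fixed points. \textit{American Journal of Mathematics}, 75:497--509, 1953.

\bibitem[Pahl(2022)]{P2022}
L.~Pahl. Polytope-form games and index/degree theories for extensive-form games. arXiv:2201.02098, 2022.

\bibitem[Pahl(2026)]{P2026}
L.~Pahl. Index and robustness of mixed equilibria: an algebraic approach. arXiv:2603.04298, 2026.

\bibitem[Pahl and Pimienta(2025)]{PP2025}
L.~Pahl and C.~Pimienta. Robust equilibria in generic extensive-form games. Sheffield Economic Research Paper 2025001, arXiv:2412.18449, 2025.

\bibitem[von Schemde(2004)]{vS2004}
A.~von Schemde. \textit{A Geometric-Combinatorial Approach to Index and Stability in Bimatrix Games}. PhD thesis, London School of Economics, 2004.

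\end{thebibliography}

\end{document}
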